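\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\setenumerate{label={\normalfont(\roman*)},itemsep=0pt}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
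\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathrm D}
\newcommand{\Hs}{\mathrm H}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title{\textbf{An intermediate value theorem for the index\\ of real and complex Hessians}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if the index of a discontinuous Hessian uniformly avoids a value, then it stays on one side of that value. This holds for real and complex Hessians, and for the index attached to any hyperbolic combination of the elementary symmetric functions. In particular \v Sver\'ak's conjecture, proved by Guerra and Tione for the real determinant, is true for the complex Monge--Amp\`ere, the $k$-Hessian and the special Lagrangian operators. We derive these results from a Morse inequality for loops of functions, which also shows that every branch of such an operator defines a quasiconvex integrand.
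\end{abstract}

\section{Introduction}

By a classical theorem of Darboux, a derivative takes intermediate values even when it is not continuous. The Hessian of a $C^{1,1}$ function is only defined almost everywhere, and for it the role of this theorem is played by Hadamard's condition: across a smooth interface the Hessian can only jump by a matrix of rank one. Hence its \emph{index}, the number of negative eigenvalues, changes by at most one. A basic problem about differential inclusions is to decide which consequences of Hadamard's condition survive when nothing is known about the interface. In 1992 \v Sver\'ak \cite{Sv} conjectured that the index cannot jump at all if $\det \D^2u\geq\delta>0$. Guerra and Tione \cite{GT} recently proved this, using that $\D u$ is then quasiregular.

Here we show that the phenomenon has a different source and is much more general. Let $\Herm(n)$ be the space of Hermitian $n\times n$ matrices, and let $\sigma_j(X)$ be the $j$-th elementary symmetric function of the eigenvalues of $X$, with $\sigma_0=1$. A \emph{hyperbolic Hessian operator} of degree $d\in\{1,\dots,n\}$ is a real linear combination
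$$P=c_0\sigma_0+\dots+c_d\sigma_d\quad\text{such that $s\mapsto P(sI)$ is monic of degree $d$ and has only real roots.}$$
It is classical, and will also follow from Section \ref{sec:loops}, that for every $X\in\Herm(n)$ we then have
$$P(X+sI)=\prod_{j=1}^d\big(s+\lambda_j(X)\big)\qquad\text{with real }\lambda_1(X)\leq\dots\leq\lambda_d(X).$$
The $\lambda_j(X)$ are the \emph{G\aa rding eigenvalues} of $X$ \cite{Ga,HL}, and we write $\ind_P(X)$ for the number of negative ones. For $P=\det$ these are the usual eigenvalues and the usual index. Up to normalization, other examples are $\sigma_d$ and the special Lagrangian operators $\Im(e^{-i\theta}\det(I+iX))$.

Throughout the paper $P$ denotes a hyperbolic Hessian operator of degree $d$, unless stated otherwise, and $u\in L^1_\loc(\Omega)$ is a real function on an open connected set $\Omega$. We treat two settings at once:
$$\Omega\subset\R^n\ \text{ and }\ \Hs u\equiv\D^2u,\qquad\text{or}\qquad\Omega\subset\C^n\ \text{ and }\ \Hs u\equiv(\partial_{\bar z_a}\partial_{z_b}u)_{a,b}.$$

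\begin{theorem}\label{thm:const}
If $\Hs u\in L^\infty_\loc(\Omega)$ and $P(\Hs u)\geq\delta>0$ a.e.\ in $\Omega$, then $\ind_P(\Hs u)$ is constant a.e.\ in $\Omega$. The same is true if $P(\Hs u)\leq-\delta<0$ a.e.\ in $\Omega$.
\end{theorem}

For the real determinant this is \cite[Theorem 1.1]{GT}. For the complex determinant it says that a bounded Levi form with uniformly positive determinant has constant signature. For $\sigma_d$ it implies that a $C^{1,1}$ solution of $\sigma_d(\D^2u)=1$ whose Hessian lies in G\aa rding's cone on a set of positive measure is $d$-convex in all of $\Omega$. In these cases $\D u$ need not be quasiregular, open or discrete.

The sign condition on $P(\Hs u)$ forces the index to skip every other value. In fact it is enough that a \emph{single} value be skipped, and the Hessian need not be bounded:

\begin{theorem}[Intermediate values]\label{thm:IVT}
Let $\Hs u\in L^d_\loc(\Omega)$, $1\leq k\leq d-1$ and $\delta>0$. Suppose that at a.e.\ point of $\Omega$
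\begin{equation}\label{eq:alt}
\text{either}\quad\lambda_k(\Hs u)\geq\delta\qquad\text{or}\quad\lambda_{k+1}(\Hs u)\leq-\delta.
\end{equation}
Then one of these two alternatives holds a.e.\ in $\Omega$.
\end{theorem}

In the first alternative the index is less than $k$, and in the second it is greater than $k$. The remaining eigenvalues may vanish or change sign, so even for the real determinant Theorem \ref{thm:IVT} lies outside the scope of quasiregular mappings. As an application, consider the \emph{Lagrangian phase} $\Theta(X)\equiv\tr\arctan X$.

\begin{corollary}\label{cor:phase}
Let $n\geq2$.
\begin{enumerate}
\item If $\Hs u\in L^n_\loc(\Omega)$ and $\Theta(\Hs u)\notin(a,b)$ a.e., where $b-a>\pi$, then either $\Theta(\Hs u)\leq a$ a.e.\ or $\Theta(\Hs u)\geq b$ a.e.
\item If $\Hs u\in L^\infty_\loc(\Omega)$ and $\Im(e^{-i\theta}\det(I+i\Hs u))=0$ a.e., then $\Theta(\Hs u)$ is constant a.e.
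\end{enumerate}
\end{corollary}

\begin{remark}[Optimality]
The index can jump by one, as the function $x_1|x_1|+x_2^2+\dots+x_n^2$ shows. The constant $\pi$ cannot be lowered, since the phase of $\frac L2x_1|x_1|$ jumps by $2\arctan L$. Finally, some uniformity is needed even for smooth functions. On $\R^3\setminus\{0\}$ the Hessian of $(|x|-1)^2$ has a.e.\ positive determinant, but its index is $2$ inside the unit ball and $0$ outside.
\end{remark}

We will obtain these statements from an inequality of isoperimetric type, in which $u$ solves no differential inclusion at all. It says that if both alternatives in \eqref{eq:alt} occur, then there is a substantial set on which neither does.

\begin{theorem}\label{thm:iso}
Let $\Hs u\in L^d_\loc(\Omega)$, $1\leq k\leq d-1$ and $\delta>0$, and set
$$E_+\equiv\{\lambda_k(\Hs u)\geq\delta\},\qquad E_-\equiv\{\lambda_{k+1}(\Hs u)\leq-\delta\}.$$
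There is a constant $C$, depending only on $n$, such that for every cube $Q$ with $2Q\Subset\Omega$
$$\min\big\{|Q\cap E_+|,\,|Q\cap E_-|\big\}\leq C\int_{2Q\setminus(E_+\cup E_-)}\ \prod_{j=1}^d\Big(1+\frac{|\lambda_j(\Hs u)|}{\delta}\Big).$$
\end{theorem}

The same method produces quasiconvex integrands. For $k\in\Z$ let
\begin{equation}\label{eq:FM}
F^P_k(X)\equiv|P(X)|\,\one_{\{\ind_P(X)=k\}},\qquad M^P_k\equiv\sum_{j\leq k}(-1)^{k-j}F^P_j .
\end{equation}

\begin{theorem}\label{thm:qc}
The integrands $F^P_k$ and $M^P_k$ are quasiconvex. That is, if $G$ is any of them, $A\in\Herm(n)$ and $\phi$ is smooth and periodic with respect to the integer lattice, then
$\fint G(A+\Hs\phi)\geq G(A)$.
\end{theorem}

\subsection{Previous results and related literature}

\v Sver\'ak \cite{Sv} proved that $F_k^{\det}$ is quasiconvex on symmetric matrices, and he proved his conjecture for $n\leq3$. Faraco and Zhong \cite{FZ} showed that $F_0^{\sigma_d}$ is quasiconvex, by means of the theory of Hessian equations on the convex branch. For the complex determinant, Theorem \ref{thm:qc} follows from Demailly's holomorphic Morse inequalities \cite{De}. We are not aware of earlier results for the intermediate, non-convex branches of other operators. The combinations of the $\sigma_j$ form the natural class here, as they are the rotation-invariant null Lagrangians; see \cite{BCO}, and \cite{DMS} for a recent treatment.

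Quasiconvexity gives information under affine or periodic boundary conditions, whereas Theorems \ref{thm:const}, \ref{thm:IVT} and \ref{thm:iso} are local. For $2\times2$ matrices there is a general local theory, due to Faraco, Kirchheim and Sz\'ekelyhidi \cite{FS,KS}. Guerra \cite{Gu} has recently used Morse theory to prove that the separating functions of that theory are quasiconvex on symmetric matrices. Inequalities like the one in Theorem \ref{thm:iso} are known as transition layer estimates. Ball and James \cite{BJ} derived such estimates for compact sets of matrices that are already known to be incompatible.

In higher dimensions the closest work is \cite{GT}. There the critical groups of $u$ are shown to be constant away from the branch set of $\D u$, which requires $\D u$ to be open and discrete. This is known when the distortion lies in $L^p$ with $p>n-1$, but it fails for general maps at $p=n-1\geq2$ \cite{HR}. Zhong \cite{Zh} has shown that for $n\geq4$ it also fails for $W^{2,n}$ solutions of $\det\D^2u=1$. Our proof does not use openness or discreteness. In Corollary \ref{cor:dist} we recover the results of \cite{GT} under the weaker assumption that the inner distortion is integrable. To our knowledge, Theorem \ref{thm:const} was known only for the real determinant and in cases which reduce to it.

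\subsection{Elements of the proof}

The main tool is an inequality for \emph{closed loops} of functions $u_t$. With $\dot u=\partial_tu_t$ and $\dot u^+=\max\{\dot u,0\}$, it reads
\begin{equation}\label{eq:intro}
\oint\!\!\int\dot u\,M^P_{k-1}(\Hs u_t)\,dx\,dt\ \leq\ \oint\!\!\int\dot u^+F^P_k(\Hs u_t)\,dx\,dt .
\end{equation}
Unlike a quasiconvexity inequality, it involves $u_t$ only on the support of $\dot u$, so it needs no boundary conditions.

For the real determinant, \eqref{eq:intro} has a simple meaning, which we describe only as motivation. Fix an affine function $\ell$, and follow the alternating sum of the Betti numbers $b_0,\dots,b_{k-1}$ of $\{u_t\leq\ell\}$ around the loop. It changes when the graph of $u_t$ is tangent to that of $\ell$. The change is determined if the index at the point of tangency is less than $k$, it vanishes if the index is greater than $k$, and it is in doubt only if the index equals $k$. The total change is zero, and integrating over $\ell$ leads to \eqref{eq:intro}.

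There is no such picture for the other operators, and the actual proof passes through complex geometry even when $u$ is a function on $\R^n$. We first prove \eqref{eq:intro} for the determinant on any compact K\"ahler manifold. Here we combine the variation formula for analytic torsion \cite{RaS,BGS}, truncated in degree, with the heat kernel asymptotics from Bismut's proof \cite{Bi} of Demailly's inequalities; compare also \cite{BB}. We then translate $u$ along rapidly oscillating holomorphic curves, which replaces the determinant by an average of determinants. The terms of this average can have different indices. However, a corrector, as in homogenization, makes all the indices equal. This step is an analytic counterpart of the interlacing families of Marcus, Spielman and Srivastava \cite{MSS2}. Finally, an argument modelled on their random swaps \cite{MSS4} shows that every hyperbolic Hessian operator is a limit of such averages.

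Under \eqref{eq:alt}, the right-hand side of \eqref{eq:intro} vanishes for all small loops around $u$, while the left-hand side is a polynomial in the loop. Its top-order terms say that $\one_{E_+}$ is a harmonic function. A harmonic function which takes only the values $0$ and $1$ is constant.

\section{A brief review of stable polynomials}\label{sec:stable}

Let $q$ be a monic real polynomial in one variable which is \emph{real-rooted}, i.e.\ has only real roots. We write $\ind q$ for the number of its positive roots, counted with multiplicity, and set
$$F_k(q)\equiv|q(0)|\one_{\{\ind q=k\}},\qquad M_k(q)\equiv\sum_{j\leq k}(-1)^{k-j}F_j(q)=(-1)^kq(0)\one_{\{\ind q\leq k\}}.$$
In each fixed degree these are continuous functions of $q$.

If $r$ is monic and real-rooted of degree $m\geq0$, let $\mathcal I(r)$ be the set of monic real polynomials $q$ of degree $m+1$ such that $q+cr$ is real-rooted for all $c\in\R$. By the Hermite--Kakeya--Obreschkoff theorem \cite[\S6.3]{RS}, $q\in\mathcal I(r)$ if and only if the roots of $q$ are real and interlace those of $r$, i.e.\ $q_1\leq r_1\leq q_2\leq\dots\leq r_m\leq q_{m+1}$.

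\begin{lemma}\label{lem:inter}
If $r(0)\neq0$ then, on $\mathcal I(r)$, $F_k(q)$ is a continuous function of $q(0)$ alone. If $r(0)=0$ then, on $\mathcal I(r)$, $F_k(q)$ is a linear function of $q(0)$.
\end{lemma}

\begin{proof}
Let $q(0)\neq0$. If $r(0)\neq0$ then $\ind q\in\{\ind r,\ind r+1\}$, and the sign of $q(0)$ decides which value is taken. If $r_i=0$ then $q_i<0<q_{i+1}$, so $\ind q=m+1-i$ does not depend on $q$.
\end{proof}

A real polynomial $P$ on $\Herm(n)$, extended to complex matrices, is \emph{stable} if $P(X+iY)\neq0$ whenever $X,Y\in\Herm(n)$ and $Y>0$. By Hurwitz's theorem, a non-zero limit of stable polynomials of bounded degree is stable. In particular the top-degree part $P_{\rm top}$ of $P$ is stable, so $P_{\rm top}(I)\neq0$ and
$$P(X+sI)=P_{\rm top}(I)\prod_j\big(s+\lambda_j(X)\big)$$
with real, ordered and continuous $\lambda_j$. We define $\ind_P$, $F^P_k$ and $M_k^P$ as in the introduction. For $s>0$ the function
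\begin{equation}\label{eq:arg}
\vartheta_P(X,s)\equiv\sum_j\arg\big(\lambda_j(X)+is\big),\qquad\arg\in[0,\pi],
\end{equation}
is a continuous argument of $P(X+isI)/P_{\rm top}(I)$. If $P(X)\neq0$ it extends continuously to $(X,0)$, with value $\pi\ind_P(X)$. We write $|X|$ for the operator norm.

\begin{lemma}\label{lem:stable}
Let $P$ be stable.
\begin{enumerate}
\item\label{it:lip} We have $|\lambda_j(X)-\lambda_j(X')|\leq|X-X'|$.
\item\label{it:lim} If $P_m\to P$ are stable and of bounded degree, there are integers $k_m$ such that $F^{P_m}_{k+k_m}\to F^P_k$ pointwise, for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $Y>0$ and $s>0$, all roots of $r\mapsto P(X+rY+isI)$ lie in the lower half-plane, so its argument is non-increasing along $\R$. Hence $\ind_P(X+Y)\leq\ind_P(X)$ whenever $P$ is non-zero at both matrices. Applying this to $X-rI$ for generic $r$ gives $\lambda_j(X+Y)\geq\lambda_j(X)$. Since $\lambda_j(X+rI)=\lambda_j(X)+r$, \ref{it:lip} follows.

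If $P(X)P(X')\neq0$, then $\pi(\ind_PX'-\ind_PX)$ is the variation of the argument of $P$ along the path $(1-r)X+rX'+ir(1-r)I$, $r\in[0,1]$, on which $P$ does not vanish. For large $m$ this difference of indices is therefore the same for $P_m$ as for $P$. So \ref{it:lim} holds with $k_m=\ind_{P_m}X'-\ind_PX'$, for any fixed $X'$ with $P(X')\neq0$.
\end{proof}

The next lemma is well known, cf.\ \cite{BoB,MSS2}. We write $\Im X=(X-X^*)/2i$.

\begin{lemma}\label{lem:random}
Let $V$ be a matrix whose columns $v_1,\dots,v_m\in\C^N$ are independent bounded random vectors. If $\Im X\geq0$ and $T$ is diagonal with $\Im T>0$, then $\E\det(V^*XV+T)\neq0$.
\end{lemma}

\begin{proof}
We argue by induction on the number of non-constant columns. If there are none, then $\Im(V^*XV+T)>0$ and the matrix is invertible. Otherwise, say $v_m$ is not constant. The expectation conditioned on $v_m=v$ has the form $\alpha(v)+T_{mm}\beta$, where $\beta$ is the analogous expectation for the first $m-1$ columns and $\alpha(v)$ does not depend on $T_{mm}$. By induction, $\beta\neq0$ and $\alpha(v)+\tau\beta\neq0$ whenever $\Im\tau>0$. Thus $\Im(\alpha(v)/\beta)\geq0$ for all $v$, and so $\Im(\E\alpha(v_m)/\beta+T_{mm})>0$.
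\end{proof}

We will use the following consequences. For Hermitian $X$, the monic polynomial $q(s)=\E\det(V^*XV+sI)$ is real-rooted. If $r$ is the polynomial obtained by deleting one column of $V$, then $q\in\mathcal I(r)$, because adding $c$ to the corresponding diagonal entry replaces $q$ with $q+cr$. Finally, expanding along the $a$-th row and column shows that $q$ depends on $v_a$ only through its \emph{covariance} $\E v_av_a^*$, and that this dependence is affine.

\section{A brief review of the Kodaira Laplacian}\label{sec:heat}

We refer to \cite{MM,BGV} for the material in this section. Let $Z$ be a compact K\"ahler manifold of complex dimension $m$, not necessarily connected, and let $(L,h)$ be a Hermitian holomorphic line bundle on $Z$. Locally $h=e^{-\varphi}$, and the \emph{curvature} of $h$ is the Hermitian form $\Hs\varphi$ on $T^{1,0}Z$. We identify it with a matrix by means of an orthonormal frame.

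A \emph{loop} on $Z$ is a smooth function $(t,x)\mapsto u_t(x)$ on $(\R/\Z)\times Z$. It defines metrics $h_t=he^{-u_t}$, whose curvatures are $R_t=\Hs\varphi+\Hs u_t$. For an integer $\nu\geq1$, let $\Box=\db\db^*+\db^*\db$ be the Kodaira Laplacian of $(L^\nu,h_t^\nu)$; it depends on $\nu$ and $t$. We write $\Tr_j$ for the trace on $L^\nu$-valued $(0,j)$-forms. We need the following facts, for $\tau>0$.

\begin{enumerate}[label=(\alph*)]
\item\label{it:duh} \emph{Duhamel's formula} \cite[\S2.7]{BGV}: $\partial_t\Tr_je^{-\tau\Box}=-\tau\Tr_j(\dot\Box\,e^{-\tau\Box})$.
\item\label{it:asy} \emph{Heat kernel asymptotics} \cite{Bi}, \cite[Theorem 1.6.1]{MM}: let $a_1,\dots,a_m$ be the eigenvalues of $R_t$, and let $\beta_\tau(a)\equiv a/(1-e^{-\tau a})$, with $\beta_\tau(0)=1/\tau$. For fixed $t,\tau$ and every $g\in C(Z)$,
$$\lim_{\nu\to\infty}\Big(\frac{2\pi}{\nu}\Big)^m\Tr_j\big(g\,e^{-\frac\tau\nu\Box}\big)=\int_Zg\sum_{|J|=j}\ \prod_{l\notin J}\beta_\tau(a_l)\prod_{l\in J}\beta_\tau(-a_l).$$
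\item\label{it:bound} \emph{Uniform bound}: $\Tr_je^{-\frac\tau\nu\Box}\leq C_\tau\nu^m$, with $C_\tau$ independent of $\nu$ and $t$.
\end{enumerate}
To see \ref{it:bound}, note that by the Weitzenb\"ock formula $2\Box\geq\nabla^*\nabla-C\nu$ uniformly in $t$. The heat trace of $\nabla^*\nabla$ is at most the rank of the bundle times the scalar heat trace \cite{HSU}.

Since $0\leq\beta_\tau(a)-a^+\leq1/\tau$, the sum in \ref{it:asy} converges uniformly to $F_j(\det(R_t+\cdot\,))$ as $\tau\to\infty$. Here $\det(R_t+\cdot\,)$ is the polynomial $s\mapsto\det(R_t+sI)$.

\section{Morse inequalities for loops}\label{sec:loops}

Given a loop $u$ on a compact manifold, we say that a family $q=q_{t,x}$ of monic real-rooted polynomials satisfies the \emph{loop inequality} if
\begin{equation}\label{eq:loop}
\oint\!\!\int\dot u\,M_{k-1}(q)\leq\oint\!\!\int\dot u^+F_k(q)\qquad\text{for all }k\in\Z.
\end{equation}
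Here $\oint$ denotes integration in $t$. Both sides are invariant under increasing reparametrizations of the loop, so all the results below extend to piecewise smooth loops.

\subsection{The determinant}

\begin{theorem}\label{thm:det}
In the setting of Section \ref{sec:heat}, the family $q=\det(R_t+\cdot\,)$ satisfies \eqref{eq:loop}.
\end{theorem}

\begin{proof}
Fix $\nu$. Let $\Pi^{\rm h},\Pi^{\rm e},\Pi^{\rm c}$ be the orthogonal projections, at time $t$, onto $\ker\Box$, $\operatorname{im}\db$ and $\operatorname{im}\db^*$. For $\tau>0$ set
$$T_j\equiv\oint\Tr_j(\dot u\,e^{-\tau\Box}),\qquad T_j^\bullet\equiv\oint\Tr_j(\dot u\,\Pi^\bullet e^{-\tau\Box}),$$
so that $T_j=T_j^{\rm h}+T^{\rm e}_j+T^{\rm c}_j$.

\smallskip\noindent\textbf{Step 1.} \emph{We have $T_j^{\rm h}=0$.}

Fix a basis of the Dolbeault group $H^{0,j}(Z,L^\nu)$, and let $\eta_1,\eta_2,\dots$ be its harmonic representatives at time $t$. They are smooth in $t$, since $\ker\Box$ has constant dimension. Each $\dot\eta_a$ is $\db$-exact, hence orthogonal to the harmonic forms. The Gram matrix $\mathcal G_{ab}=\langle\eta_a,\eta_b\rangle_t$ therefore satisfies $\dot{\mathcal G}_{ab}=-\nu\langle\dot u\,\eta_a,\eta_b\rangle_t$. Thus $\partial_t\log\det\mathcal G=-\nu\Tr_j(\dot u\,\Pi^{\rm h})$, and we integrate around the loop.

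\smallskip\noindent\textbf{Step 2.} \emph{We have $T^{\rm c}_j=T^{\rm e}_{j+1}$.}

The adjoint of $\db$ at time $t$ is $e^{\nu u_t}\db^*_he^{-\nu u_t}$, where $\db^*_h$ is the adjoint for the fixed metric $h^\nu$. Hence
$$\dot\Box=\nu\big(\db\,\dot u\,\db^*-\db\db^*\dot u+\dot u\,\db^*\db-\db^*\dot u\,\db\big).$$
Set $A_j(\tau)\equiv\Tr_j(\dot u\,\db^*\db e^{-\tau\Box})$ and $B_j(\tau)\equiv\Tr_j(\dot u\,\db\db^*e^{-\tau\Box})$. The operators $\db$ and $\db^*$ commute with $\Box$, so by \ref{it:duh} and the cyclicity of the trace
$$\partial_t\Tr_je^{-\tau\Box}=-\tau\nu\big[(A_{j-1}-B_j)+(A_j-B_{j+1})\big].$$
The left-hand side integrates to zero around the loop, and $A_{-1}=B_0=0$. By induction on $j$ we get $\oint A_j(\tau')=\oint B_{j+1}(\tau')$ for all $\tau'>0$. We now integrate over $\tau'\in(\tau,\infty)$, using
$$\int_\tau^\infty\db^*\db e^{-\tau'\Box}\,d\tau'=\Pi^{\rm c}e^{-\tau\Box},\qquad\int_\tau^\infty\db\db^*e^{-\tau'\Box}\,d\tau'=\Pi^{\rm e}e^{-\tau\Box}.$$
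Fubini's theorem applies, since $|A_j(\tau')|$ and $|B_j(\tau')|$ are at most $\|\dot u\|_\infty\Tr_j(\Box e^{-\tau'\Box})$.

\smallskip\noindent\textbf{Step 3.} \emph{Conclusion.}

By the previous steps the following sum telescopes. Since $0\leq\Pi^{\rm e}e^{-\tau\Box}\leq e^{-\tau\Box}$, we obtain
$$\sum_{j\leq k-1}(-1)^{k-1-j}T_j=T^{\rm e}_k\leq\oint\Tr_k(\dot u^+e^{-\tau\Box}).$$
Replace $\tau$ with $\tau/\nu$, multiply by $(2\pi/\nu)^m$ and let $\nu\to\infty$, using \ref{it:asy}, \ref{it:bound} and dominated convergence. Then let $\tau\to\infty$.
\end{proof}

\subsection{Averaging over curves}

Let $\T^N\equiv\C^N/(\Z+i\Z)^N$. If $G\in\Herm(N)$ has entries in $\Z+i\Z$, then by the Appell--Humbert theorem there is a Hermitian holomorphic line bundle $L_G$ on $\T^N$ with constant curvature $\pi G$. If $G>0$, then $L_G^3$ is very ample \cite{BL}.

Let $C$ be a compact Riemann surface with a K\"ahler metric and let $\gamma\colon C\to\T^N$ be holomorphic. For $w\in C$, let $v(w)\in\C^N$ be the image under $d\gamma$ of a unit vector at $w$. The matrix $v(w)v(w)^*$ does not depend on the choice of this vector.

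\begin{lemma}\label{lem:curve}
The matrices $\fint_Cvv^*$, with $C$ connected, are dense among the positive semidefinite matrices.
\end{lemma}

\begin{proof}
Let $G>0$ be as above, and let $C\subset\T^N$ be the intersection of $N-1$ generic divisors in $|L_G^3|$. By Bertini's theorem $C$ is a smooth connected curve. Let $\omega_X$ be the constant $(1,1)$-form associated with $X\in\Herm(N)$. Up to positive factors independent of $X$, the quantities
$$\int_Cv^*Xv,\qquad\int_C\omega_X,\qquad\int_{\T^N}\omega_X\wedge\omega_G^{N-1},\qquad\tr(G^{-1}X)$$
coincide. So $\fint_Cvv^*$ is a positive multiple of $G^{-1}$, and rescaling the metric of $C$ gives every such multiple. These matrices are dense.
\end{proof}

Let $\Sigma=(\Sigma_1,\dots,\Sigma_j)$ be a list of positive semidefinite $N\times N$ matrices, and let $Z$ be a compact K\"ahler manifold, possibly a point. For a Hermitian form $X$ on $T^{1,0}_zZ\oplus\C^N$ we define
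$$q_\Sigma(X)(s)\equiv\E\det(V^*XV+sI).$$
Here the columns of $V$ are an orthonormal basis of $T^{1,0}_zZ$, followed by $j$ independent random vectors in $\C^N$ with covariances $\Sigma_1,\dots,\Sigma_j$. By Section \ref{sec:stable}, $q_\Sigma(X)$ is monic, real-rooted and continuous in $(\Sigma,X)$. It does not depend on the choice of basis. The next result is the central step of the paper.

\begin{proposition}\label{prop:avg}
For every $\Sigma$ and $Z$, every Hermitian holomorphic line bundle $(L,h)$ on $Z\times\T^N$ and every loop $u$ on $Z\times\T^N$, the family $q=q_\Sigma(R_t)$ satisfies \eqref{eq:loop}.
\end{proposition}

\begin{proof}
We argue by induction on the length $j$ of $\Sigma$, for all $Z$ at once. For $j=0$, apply Theorem \ref{thm:det} on each slice $Z\times\{a\}$ and integrate over $a$; if $Z$ is a point, the left-hand side of \eqref{eq:loop} vanishes.

Assume the claim for a list $\Sigma$ of length $j$, and let us prove it for $(\Sigma,\Sigma_{j+1})$. By continuity and Lemma \ref{lem:curve}, we may assume that $\Sigma_{j+1}=\fint_Cvv^*$ for some $\gamma\colon C\to\T^N$ with $C$ connected. For $x\in Z\times\T^N$ and $w\in C$ consider the polynomials
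$$r\equiv q_\Sigma(R_t(x)),\qquad q_w\equiv q_{(\Sigma,v(w)v(w)^*)}(R_t(x)),\qquad\bar q\equiv q_{(\Sigma,\Sigma_{j+1})}(R_t(x)).$$
By the remarks after Lemma \ref{lem:random}, $q_w$ and $\bar q$ belong to $\mathcal I(r)$, and $\fint_Cq_w\,dw=\bar q$.

\smallskip\noindent\textbf{Step 1.} \emph{If $c=c(t,x,w)$ is smooth and $\fint_Cc\,dw=0$ for all $(t,x)$, then}
\begin{equation}\label{eq:twoscale}
\oint\!\!\int_{Z\times\T^N}\dot u\,\fint_CM_{k-1}(q_w+cr)\,dw\leq\oint\!\!\int_{Z\times\T^N}\dot u^+\fint_CF_k(q_w+cr)\,dw.
\end{equation}

Since $C$ is connected, solving a Poisson equation on $C$ gives a smooth $\psi_t(x,w)$ whose complex Hessian in $w$, evaluated on a unit vector, equals $c$. For an integer $\ell\geq1$ let
$$C_\ell\equiv\{(w,b)\in C\times\T^N:\gamma(w)=\ell b\},$$
with projections $\pi_\ell\colon C_\ell\to C$ and $\gamma_\ell\colon C_\ell\to\T^N$. The map $\pi_\ell$ is a finite unramified covering, and we give $C_\ell$ the pulled-back metric multiplied by $\ell^{-2}$. Then $d\pi_\ell$ has norm $\ell$, while $d\gamma_\ell$ maps a unit vector at $\zeta\in C_\ell$ to $v(\pi_\ell\zeta)$. Set $Z'\equiv Z\times C_\ell$ and
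$$\Phi\colon Z'\times\T^N\to Z\times\T^N,\qquad\Phi(z,\zeta,a)\equiv(z,a+\gamma_\ell(\zeta)).$$
This map is holomorphic, and $d\Phi$ is bounded independently of $\ell$. We apply the inductive hypothesis on $Z'\times\T^N$, to the bundle $\Phi^*(L,h)$ and the loop
$$u'_t\equiv u_t\circ\Phi+\ell^{-2}\psi_t\circ(\Phi,\pi_\ell).$$
Complex Hessians pull back under holomorphic maps. So, uniformly as $\ell\to\infty$, and with $c$ evaluated at $(x,w)=(\Phi,\pi_\ell)$,
$$\dot u'=\dot u\circ\Phi+O(\ell^{-2}),\qquad R'_t=\Phi^*R_t+c\,g_\ell+O(\ell^{-1}),$$
where $g_\ell$ is the metric of $C_\ell$, viewed as a Hermitian form on $Z'\times\T^N$.

The columns that define $q_\Sigma$ on $Z'\times\T^N$ are a basis of $T^{1,0}Z$, a unit vector tangent to $C_\ell$, and the $j$ random vectors. The differential $d\Phi$ sends the unit vector to $v(w)$ and leaves the other columns unchanged. The term $c\,g_\ell$ only adds $c$ to the diagonal entry of the unit vector. Hence
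$$q_\Sigma(R'_t)=q_w+cr+O(\ell^{-1}).$$
Moreover, $(\Phi,\pi_\ell)$ pushes the normalized volume of $Z'\times\T^N$ forward to that of $Z\times\T^N\times C$. Letting $\ell\to\infty$ and using the continuity of $F_k$ and $M_{k-1}$, we obtain \eqref{eq:twoscale}.

\smallskip\noindent\textbf{Step 2.} \emph{Choice of the corrector.}

For $\eta>0$ take
$$c_\eta\equiv\big(\bar q(0)-q_w(0)\big)\frac{r(0)}{r(0)^2+\eta},$$
which is smooth and has zero mean in $w$. The polynomial $q_w+c_\eta r$ lies in $\mathcal I(r)$, and its value at $0$ is
$$\bar q(0)+\frac{\eta}{r(0)^2+\eta}\big(q_w(0)-\bar q(0)\big).$$
This is bounded uniformly in $(\eta,t,x,w)$. At points $(t,x)$ where $r(0)\neq0$ it converges to $\bar q(0)$ as $\eta\to0$, and at points where $r(0)=0$ its mean over $w$ is $\bar q(0)$. In both cases Lemma \ref{lem:inter} gives
$$\lim_{\eta\to0}\fint_CF_k(q_w+c_\eta r)\,dw=F_k(\bar q)\qquad\text{for all }k.$$
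By dominated convergence, \eqref{eq:twoscale} becomes \eqref{eq:loop} for $\bar q$.
\end{proof}

\subsection{Hessian operators}

\begin{definition}
A stable polynomial $P$ on $\Herm(n)$ is \emph{admissible} if, for all $A\in\Herm(n)$, all loops $u$ on $\T^n$ and all $k\in\Z$,
\begin{equation}\label{eq:adm}
\oint\!\!\int_{\T^n}\dot u\,M^P_{k-1}(A+\Hs u_t)\leq\oint\!\!\int_{\T^n}\dot u^+F^P_k(A+\Hs u_t).
\end{equation}
\end{definition}

Non-zero real multiples of admissible polynomials are admissible. By Lemma \ref{lem:stable}\ref{it:lim} and dominated convergence, so are non-zero limits of admissible polynomials of bounded degree.

We call \emph{model polynomial} a polynomial on $\Herm(n)$ of the form
\begin{equation}\label{eq:model}
P(X)=\E\det\big(V^*(X\oplus0+B)V\big),
\end{equation}
where $N\geq n$, $B\in\Herm(N)$, and the columns $v_1,\dots,v_m\in\C^N$ of $V$ are independent and bounded.

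\begin{lemma}\label{lem:model}
Every non-zero model polynomial is admissible.
\end{lemma}

\begin{proof}
Let $p(X,s)\equiv\E\det(V^*(X\oplus0+B)V+sI)$, so that $P=p(\cdot,0)$. By Lemma \ref{lem:random}, $p(X,i\tau)\neq0$ if $\Im X\geq0$ and $\tau>0$. Letting $\tau\to0$, Hurwitz's theorem shows that $P$ is stable.

Hence $p(X+isI,i\tau)$ does not vanish on the convex set $\{X\in\Herm(n),\ s,\tau\geq0,\ s+\tau>0\}$, and it has a continuous argument there. On $\{\tau=0\}$ this argument differs by a constant from $\vartheta_P(X,s)$, defined in \eqref{eq:arg}. On $\{s=0\}$ it differs by a constant from the analogous sum for the polynomial $p(X,\cdot)$. It also extends continuously to $(X,0,0)$ when $P(X)\neq0$. Therefore $\ind_P(X)-\ind p(X,\cdot)$ is constant on $\{P\neq0\}$.

It thus suffices to prove \eqref{eq:loop} for $q=p(A+\Hs u_t,\cdot)$. Regard $u$ as a loop on $\T^N$ which depends only on the first $n$ variables. Then $q=q_\Sigma(B'+\Hs u_t)$, where $Z$ is a point, $\Sigma_a=\E v_av_a^*$ and $B'=A\oplus0+B$. If $B'=\pi G$, with $G$ having entries in $\Z+i\Z$, we apply Proposition \ref{prop:avg} to $L_G$. Since $F_k(q_\Sigma(\kappa X))=\kappa^mF_k(q_\Sigma(X))$ for $\kappa>0$, the inequality extends to all positive multiples of such matrices, and then to all $B'$ by continuity.
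\end{proof}

For a reflection $S=I-2ee^*$, where $e\in\C^n$ is a unit vector, set
$$\mathcal D_SP(X)\equiv\tfrac12\big(P(X)+P(SXS)\big).$$

\begin{lemma}\label{lem:refl}
If $P$ is a model polynomial, then so is $-\mathcal D_SP$.
\end{lemma}

\begin{proof}
Let $P$ be as in \eqref{eq:model}. We write $B[v]=v^*Bv$, we let $x(v)\in\C^n$ be the first $n$ coordinates of $v\in\C^N$, and we set $\Pi\equiv I-ee^*$. On $\C^n\oplus\C^N\oplus\C^2$ consider the Hermitian form
$$B'[y,v,\xi]\equiv B[v]+2\Re\big(\bar\xi_1\,e^*y-\bar\xi_2\,e^*x(v)\big).$$
Let $\epsilon=\pm1$ be a uniform random sign, independent of $V$, and take the independent columns
$$v'_a\equiv(\Pi x(v_a),v_a,0)\quad(a\leq m),\qquad v'_{m+1}\equiv(e,0,0),\qquad v'_{m+2}\equiv(0,0,(1,\epsilon)).$$
At the vector $\sum_{a\leq m}c_av'_a+\alpha v'_{m+1}+\beta v'_{m+2}$, the form $X\oplus0+B'$ takes the value
$$X[\Pi x+\alpha e]+B[v]+2\Re\big(\bar\beta(\alpha-\epsilon\,e^*x)\big),\qquad\text{where }v=\sum_{a\le m}c_av_a,\quad x=x(v).$$
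Make the unimodular change of variables $\alpha'=\alpha-\epsilon\,e^*x$. In the variables $(c,\alpha',\beta)$, the last row and the last column of the matrix of this form each have a single non-zero entry, equal to $1$, in position $\alpha'$. Its determinant is therefore minus that of the form $c\mapsto X[\Pi x+\epsilon(e^*x)e]+B[v]$. The vector $\Pi x+\epsilon(e^*x)e$ equals $x$ if $\epsilon=1$ and $Sx$ if $\epsilon=-1$, so taking expectations gives the claim.
\end{proof}

\begin{theorem}\label{thm:loop}
Every hyperbolic Hessian operator is stable and admissible.
\end{theorem}

\begin{proof}
A combination of the $\sigma_j$ is determined by its restriction $f(s)=P(sI)$ to the multiples of the identity. If $d<n$ then $f$ is the limit of $f(s)(1+\e s)^{n-d}$, so we may assume that $d=n$. Then $f(s)=\det(sI+B)$ for some $B\in\Herm(n)$. Let $P_0(X)\equiv\det(X+B)$, which is a model polynomial. We claim that
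\begin{equation}\label{eq:haar}
P(X)=\int_{U(n)}P_0(UXU^*)\,dU .
\end{equation}
Indeed, the right-hand side is unitarily invariant, and on diagonal matrices it is symmetric and affine in each entry. So it is a combination of the $\sigma_j$, and it equals $f(s)$ at $sI$.

Give the space of polynomials of degree at most $n$ a $U(n)$-invariant inner product, so that each $\mathcal D_S$ is an orthogonal projection. Let $\mathcal K$ be the closure of the set of all polynomials $\mathcal D_{S_1}\cdots\mathcal D_{S_l}P_0$. It is compact and invariant under every $\mathcal D_S$. By \eqref{eq:haar}, each element of $\mathcal K$ has $U(n)$-average $P$, and in particular is non-zero. By Lemmas \ref{lem:model} and \ref{lem:refl}, each element of $\mathcal K$ is admissible.

An element of $\mathcal K$ of minimal norm is fixed by every $\mathcal D_S$, hence it is invariant under conjugation by every reflection. For $n\geq2$ the reflections generate a non-central normal subgroup of $U(n)$, whose closure therefore contains $SU(n)$. So this element is $U(n)$-invariant, as is automatic for $n=1$. It thus coincides with its average $P$.
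\end{proof}

\section{Proofs of the main results}

The real case of each statement follows from the complex one. Indeed, if $u$ is defined on $\Omega\subset\R^n$, then the complex Hessian of $z\mapsto4u(\Re z)$ is $\D^2u(\Re z)$. We may therefore work in $\C^n$. We drop the superscript $P$ from $F_k^P$ and $M_k^P$.

\begin{proof}[Proof of Theorem \ref{thm:qc}]
For $c>0$, apply \eqref{eq:adm} to the polygonal loop $\phi\to\phi+c\to c\to0\to\phi$. The second and fourth sides contribute terms which do not depend on $c$. Dividing by $c$ and letting $c\to\infty$, we get
$$\fint M_{k-1}(A+\Hs\phi)-M_{k-1}(A)\leq\fint F_k(A+\Hs\phi).$$
Since $F_k=M_k+M_{k-1}$, this says that $\fint M_k(A+\Hs\phi)\geq M_k(A)-F_k(A)$. The reversed loop, with $k+1$ in place of $k$, gives in the same way $\fint M_k(A+\Hs\phi)\geq M_k(A)-F_{k+1}(A)$. At least one of $F_k(A)$ and $F_{k+1}(A)$ vanishes, so $M_k$ is quasiconvex. Hence so is $F_k=M_k+M_{k-1}$.
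\end{proof}

We now localize Theorem \ref{thm:loop}.

\begin{lemma}\label{lem:local}
Let $\Hs u\in L^d(Q)$ for an open cube $Q$, and let $\phi_t$ be a piecewise smooth loop of smooth functions supported in a fixed compact subset of $Q$. Then
$$\Big|\oint\!\!\int_Q\dot\phi\,M_{k-1}(\Hs u+\Hs\phi_t)\Big|\leq\oint\!\!\int_Q|\dot\phi|\,F_k(\Hs u+\Hs\phi_t).$$
\end{lemma}

\begin{proof}
The rescaling $u\mapsto\rho^{-2}u(z_0+\rho\,\cdot)$ preserves the values of the Hessian, so we may assume that $Q$ embeds in $\T^n$. The integrands $F_k,M_{k-1}$ are continuous and bounded by $C(1+|X|^d)$, so by mollification we may assume that $u$ is smooth near the support of $\phi$. Multiplying $u$ by a cutoff which equals $1$ near that support, we may regard it as a smooth function on $\T^n$. Now apply \eqref{eq:adm}, with $A=0$, to $u+\phi_t$ and to $u+\phi_{-t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
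By scaling we may take $Q=(-1,1)^{2n}$. Let $W$ be the integral on the right-hand side of the statement. Below, $c$, $C$ and $\kappa$ are positive constants depending only on $n$. If $Y\in\Herm(n)$ and $|Y|<\delta$, then Lemma \ref{lem:stable}\ref{it:lip} shows that, at the matrix $\Hs u+Y$,
\begin{equation}\label{eq:three}
\begin{aligned}
&F_k=0\ \text{ and }\ M_{k-1}=(-1)^{k-1}P&&\text{in }E_+,\\
&F_k=0\ \text{ and }\ M_{k-1}=0&&\text{in }E_-,\\
&F_k+|M_{k-1}|\leq\textstyle\prod_j\big(\delta+|\lambda_j(\Hs u)|\big)&&\text{everywhere.}
\end{aligned}
\end{equation}

\smallskip\noindent\textbf{Step 1.} \emph{If $\phi\in C_c^\infty(\frac32Q)$ and $|\Hs\phi|\leq\frac12$, then}
\begin{equation}\label{eq:step1}
\Big|\int_{E_+}\big[P(\Hs u+\delta\,\Hs\phi)-P(\Hs u)\big]\Big|\leq C\delta^dW.
\end{equation}

Since $\Delta\phi=4\tr\Hs\phi$, the maximum principle gives $|\phi|\leq C$. Fix $\psi\in C_c^\infty(2Q)$ with $0\leq\psi\leq\kappa$, $|\Hs\psi|\leq\frac14$ and $\psi=\kappa$ in $\frac32Q$. We apply Lemma \ref{lem:local} in $2Q$ to the polygonal loop
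$$0\to\delta\phi\to\delta(\phi+\psi)\to\delta\psi\to0.$$
By \eqref{eq:three}, we obtain
$$\Big|\int_{2Q\cap E_+}\oint\dot\phi_t\,P(\Hs u+\Hs\phi_t)\Big|\leq C\delta^{d+1}W,$$
where $\phi_t$ denotes the loop. At points outside $\frac32Q$ the loop traces a segment back and forth, so the inner integral vanishes. At points of $\frac32Q$ we have $\Hs\psi=0$. There the first and third sides cancel, while the other two contribute $\delta\kappa\,[P(\Hs u+\delta\,\Hs\phi)-P(\Hs u)]$. This proves \eqref{eq:step1}.

\smallskip\noindent\textbf{Step 2.} \emph{For all $\phi_1\in C_c^\infty(\frac54Q)$ we have}
\begin{equation}\label{eq:step2}
\Big|\int_{E_+}\Delta\phi_1\Big|\leq CW\|\D^2\phi_1\|_\infty .
\end{equation}

We may assume that $\|\D^2\phi_1\|_\infty=1$. Fix $\phi_0\in C^\infty_c(\frac32Q)$ with $\phi_0=|z|^2$ in $\frac54Q$. The function
$$J(a,b)\equiv\delta^{-d}\int_{E_+}\big[P(\Hs u+\delta a\,\Hs\phi_0+\delta b\,\Hs\phi_1)-P(\Hs u)\big]$$
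is a polynomial of degree at most $d$. By Step 1, $|J(a,b)|\leq CW$ for $|a|,|b|\leq c$, so all the coefficients of $J$ are bounded by $CW$. Its part of degree $d$ is $\int_{E_+}P_{\rm top}(a\Hs\phi_0+b\Hs\phi_1)$, where $P_{\rm top}=\binom nd^{-1}\sigma_d$. Since $\Hs\phi_0=I$ on the support of $\phi_1$, the coefficient of $a^{d-1}b$ is
$$\int_{E_+}\D P_{\rm top}(I)[\Hs\phi_1]=\frac dn\int_{E_+}\tr\Hs\phi_1=\frac d{4n}\int_{E_+}\Delta\phi_1 .$$

\smallskip\noindent\textbf{Step 3.} \emph{Conclusion.}

Let $\chi\equiv\one_{2Q\cap E_+}$. By \eqref{eq:step2} and the Hahn--Banach theorem there are signed measures $\mu_{ab}$, of total variation at most $CW$, such that $\Delta\chi=\sum_{a,b}\partial_a\partial_b\mu_{ab}$ in $\frac54Q$, in real coordinates. Let $g$ be the tempered distribution with Fourier transform $\hat g=\sum\xi_a\xi_b|\xi|^{-2}\hat\mu_{ab}$. Then $h\equiv\chi-g$ is harmonic in $\frac54Q$. So, if $\rho_r$ is a radial mollifier at scale $r\leq\frac18$,
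$$h=\chi*\rho_r-g*\rho_r\qquad\text{in }Q.$$
Taking $r=\frac18$ and using $|\hat g|\leq CW$, we find $|\D h|\leq C(1+W)$ in $Q$. On the other hand, the weak $(1,1)$ estimate of Calder\'on and Zygmund gives $|\{|g*\rho_r|>\frac14\}|\leq CW$ for all $r$. Letting $r\to0$,
\begin{equation}\label{eq:weak}
\big|Q\cap\{|\chi-h|>\tfrac14\}\big|\leq CW.
\end{equation}

We may assume that $W$ is smaller than any given dimensional constant, as otherwise the theorem is trivial. If $h=\frac12$ at a point of $Q$, then $|h-\frac12|<\frac14$ on a subset of $Q$ of measure at least $c$. Since $\chi\in\{0,1\}$, this contradicts \eqref{eq:weak}. So either $h<\frac12$ in $Q$, and then $|Q\cap E_+|\leq CW$ by \eqref{eq:weak}, or $h>\frac12$ in $Q$, and then $|Q\cap E_-|\leq|Q\setminus E_+|\leq CW$.
\end{proof}

We now prove a more general version of Theorem \ref{thm:IVT}, in which the gap around zero is allowed to degenerate. We abbreviate $\lambda_j=\lambda_j(\Hs u)$.

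\begin{theorem}\label{thm:general}
Let $\Hs u\in L^d_\loc(\Omega)$ and $1\leq k\leq d-1$. Suppose that $\lambda_k\lambda_{k+1}>0$ a.e.\ in $\Omega$ and that
$$\mathcal K_k\equiv\prod_{j=1}^d\Big(1+\frac{|\lambda_j|}{m_k}\Big)\in L^1_\loc(\Omega),\qquad\text{where }m_k\equiv\min\{|\lambda_k|,|\lambda_{k+1}|\}.$$
Then either $\lambda_k>0$ a.e.\ or $\lambda_{k+1}<0$ a.e.\ in $\Omega$.
\end{theorem}

\begin{proof}
As $\delta\searrow0$, the sets $E_+$ and $E_-$ increase to $\{\lambda_k>0\}$ and $\{\lambda_{k+1}<0\}$. Up to a null set, the complement of their union is $\{m_k<\delta\}$. Hence the integral in Theorem \ref{thm:iso} is at most $\int_{2Q\cap\{m_k<\delta\}}\mathcal K_k$, which tends to zero. So the sign of $\lambda_k$ is a.e.\ constant in every cube $Q$ with $2Q\Subset\Omega$, and $\Omega$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:IVT}]
Here $m_k\geq\delta$, and $|\lambda_j|\leq|\lambda_j(0)|+|\Hs u|$ by Lemma \ref{lem:stable}\ref{it:lip}. Thus $\mathcal K_k\in L^1_\loc(\Omega)$, and Theorem \ref{thm:general} applies.
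\end{proof}

\begin{corollary}\label{cor:dist}
Let $\Hs u\in L^d_\loc(\Omega)$, and suppose that $P(\Hs u)>0$ a.e., or that $P(\Hs u)<0$ a.e. If
$$K_I\equiv\frac{|P(\Hs u)|}{\min_j|\lambda_j|^d}\in L^1_\loc(\Omega),$$
then $\ind_P(\Hs u)$ is constant a.e.\ in $\Omega$.
\end{corollary}

\begin{proof}
The parity of the index is a.e.\ constant. Suppose that two values $i<i'$ are taken on sets of positive measure, and let $k=i+1$. Then $1\leq k\leq d-1$ and the index is a.e.\ different from $k$, so $\lambda_k\lambda_{k+1}>0$ a.e. Moreover $\mathcal K_k\leq2^dK_I$. This contradicts Theorem \ref{thm:general}.
\end{proof}

For the real determinant, $K_I$ is the inner distortion of $\D u$. It is at most $K^{n-1}$, where $K=|\D^2u|^n/\lvert\det\D^2u\rvert$ is the distortion used in \cite{GT}. Under the assumptions of \cite[Theorem 5.3]{GT}, a non-constant map has a.e.\ positive Jacobian \cite[Theorem 2.1]{GT}. So Corollary \ref{cor:dist} contains that result, and for maps with positive Jacobian it also covers the endpoint $K\in L^{n-1}_\loc$.

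\begin{proof}[Proof of Theorem \ref{thm:const}]
The $\lambda_j$ are locally bounded and their product is bounded away from zero. Hence $K_I$ is locally bounded, and Corollary \ref{cor:dist} applies.
\end{proof}

Theorem \ref{thm:const} also separates the branches of the equation $P(\Hs u)=0$.

\begin{corollary}\label{cor:branch}
Suppose that the roots of $s\mapsto P(sI)$ are simple. If $\Hs u\in L^\infty_\loc(\Omega)$ and $P(\Hs u)=0$ a.e., then there is $j$ such that $\lambda_j(\Hs u)=0$ a.e.\ in $\Omega$.
\end{corollary}

\begin{proof}
There is $\e>0$ such that $P+\eta$ is a hyperbolic Hessian operator for all $|\eta|\leq\e$. By Theorem \ref{thm:const}, both $\ind_{P+\e}(\Hs u)$ and $\ind_{P-\e}(\Hs u)$ are a.e.\ constant.

Let $P(X)=0$. The polynomial $s\mapsto P(X+sI)+\eta$ is real-rooted for all $|\eta|\leq\e$, so for $\eta=0$ its root $s=0$ is simple. Thus $\lambda_j(X)=0$ for a unique $j$. The number $\ind_{P+\eta}(X)$ is constant on each of the intervals $[-\e,0)$ and $(0,\e]$. By continuity of the roots its two values lie in $\{j-1,j\}$, and they have opposite parity. Hence $j=\max\{\ind_{P+\e}(X),\ind_{P-\e}(X)\}$, and the claim follows.
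\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:phase}]
The polynomial
$$\Im\big(e^{-i\theta}\det(I+iX)\big)=|\det(I+iX)|\,\sin(\Theta(X)-\theta)$$
is a combination of the $\sigma_j$. For every $X$, the function $s\mapsto\Theta(X-sI)$ is $n$-Lipschitz and decreases strictly from $n\pi/2$ to $-n\pi/2$. The set $(\theta+\pi\Z)\cap(-n\pi/2,n\pi/2)$ has $n$ elements, unless the coefficient of $\sigma_n$ vanishes, in which case it has $n-1$. Call these elements $\theta_1>\dots>\theta_d$. It follows that a multiple $P$ of our polynomial is a hyperbolic Hessian operator of degree $d$ with simple roots, and that its eigenvalues are determined by $\Theta(X-\lambda_j(X)I)=\theta_j$. Part (ii) is now a case of Corollary \ref{cor:branch}.

For (i), we may assume that $-n\pi/2<a<b<n\pi/2$, as otherwise there is nothing to prove. Choose $\theta$ with $a<\theta<\theta+\pi<b$, and choose $k$ with $\theta_k=\theta+\pi$ and $\theta_{k+1}=\theta$. If $\Theta(X)\geq b$ then $\lambda_k(X)\geq(b-\theta-\pi)/n$, and if $\Theta(X)\leq a$ then $\lambda_{k+1}(X)\leq-(\theta-a)/n$. We conclude by Theorem \ref{thm:IVT}.
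\end{proof}

We do not determine the optimal integrability in Theorem \ref{thm:general} and Corollary \ref{cor:dist}. In another direction, the proof of Theorem \ref{thm:qc} applies to every admissible polynomial, and by Lemma \ref{lem:model} there are many of these without rotational symmetry, such as mixed discriminants. This suggests:

\begin{question}
Is every stable linear combination of minors admissible?
\end{question}

\end{document}
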